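\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\tv}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ex}{Ex}

\title{Mixing of exclusion and adjacent transposition chains\\ with arbitrary position-dependent biases}
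\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the adjacent transposition shuffle in which every edge of the segment has its own bias, of either sign, and the exclusion processes onto which it projects. For every environment with bounded biases and every number of particles, we determine the relaxation time of the exclusion process up to a constant factor. It is that of a single walker in the potential obtained by folding the original one at the Fermi level. This is an asymmetric counterpart, on the segment, of Aldous' spectral gap conjecture. For elliptic rates we also determine the mixing times of both chains up to logarithmic factors, and the stationary current of the open system up to a constant factor. As a consequence we characterize the elliptic environments on $\mathbb Z$ that admit a nonreversible stationary distribution, answering a question of Chayes and Liggett (2007) in that case. All of these results rest on a moving particle lemma whose constant does not depend on the range of the potential.
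\end{abstract}

\section{Introduction}

A biased adjacent transposition chain repeatedly picks two neighbors in a list and reorders them at random. When all comparisons have the same bias, algebraic structure leads to very precise results. We ask what can be said when the bias varies from place to place with no structure at all, and may point in either direction.

Let $n\ge2$ and $[n]=\{1,\dots,n\}$. We call the pair $\{x,x+1\}$ the \emph{edge} $x$. Given $p_1,\dots,p_{n-1}\in(0,1)$, the \emph{shuffle} is the continuous-time chain on $S_n$ in which each edge rings at rate one. When edge $x$ rings, its two labels are put in increasing order with probability $p_x$, and in decreasing order otherwise.

The positions of the $k$ largest labels form an \emph{exclusion process}. For $1\le k\le n-1$ and positive rates $(r_x,\ell_x)_{x<n}$, this is the chain on $\Omega=\{\eta\in\{0,1\}^n:|\eta|=k\}$ with the following transitions:
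\begin{itemize}
\item a particle at $x$ jumps to $x+1$ at rate $r_x$, if $x+1$ is empty;
\item a particle at $x+1$ jumps to $x$ at rate $\ell_x$, if $x$ is empty.
\end{itemize}
The shuffle gives $r_x=p_x$ and $\ell_x=1-p_x$. The exclusion process is reversible with respect to
\begin{equation}\label{eq:pi}
\pi(\eta)\propto\prod_x w_x^{\eta_x},\qquad\text{where}\qquad \frac{w_{x+1}}{w_x}=\frac{r_x}{\ell_x}.
\end{equation}
We write $\cL$ for its generator, $P_t$ for its semigroup, and $\Trel$ for its inverse spectral gap. The mixing time is
\[
\Tmix=\inf\Big\{t:\max_\eta\|P_t(\eta,\cdot)-\pi\|_\tv\le1/4\Big\}.
\]

Constant rates are well understood. The order of the mixing time is due to Wilson~\cite{Wilson} in the symmetric case, to Benjamini, Berger, Hoffman and Mossel~\cite{BBHM} for a fixed bias, and to Levin and Peres~\cite{LP16} for a vanishing bias; for cutoff see~\cite{Lacoin,LL}. When the rates vary but $r_x=\ell_x$, the spectral gap equals that of one particle. This is a case of Aldous' conjecture, proved for all graphs by Caputo, Liggett and Richthammer~\cite{CLR}; see~\cite{TY} for cutoff with such rates. When the potential $\log w$ is bounded, diffusive bounds on the gap are known from the study of lattice gases with site disorder~\cite{Caputo,Quastel}.

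Much less is known when the biases vary and the potential is unbounded. Schmid~\cite{Schmid} studied ballistic i.i.d.\ environments. For transient i.i.d.\ environments, Lacoin and Yang~\cite{LY} placed the mixing time between two different powers of $n$. For a general environment, their lower bound is linear in $n$ and their upper bound is exponential.

A parallel line of work lets the bias $p_{i,j}$ depend on the two labels. Gheissari, Lee and Vigoda~\cite{GLV} found the order of the mixing time when $p_{i,j}>1/2+\eps$ for all $i<j$. Greaves and Zhu~\cite{GZ} proved Fill's conjecture on the spectral gap for monotone $p_{i,j}$. The paper~\cite{GLV}, which is our starting point, asks for more general conditions ensuring rapid mixing. The exclusion process with rates $(p_x,1-p_x)$ is an instance of that chain, by the staircase encoding of~\cite{BMRS}. Indeed, set $p_{i,j}=1$ for $i<j$ within each of the classes $[1,n-k]$ and $[n-k+1,n]$, set $p_{i,n-k+j}=p_{i+j-1}$ between the classes, and restrict to the recurrent states. These instances are in general neither positively biased nor monotone. For them we obtain a necessary and sufficient condition.

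Fix $\alpha\in(0,1)$. We use one of two conditions on the rates, the second being the stronger:
\begin{enumerate}
\item \emph{Bounded bias}: $\alpha\le r_x/\ell_x\le1/\alpha$ for all $x$.
\item \emph{Ellipticity}: $r_x,\ell_x\in[\alpha,1]$ for all $x$.
\end{enumerate}
Throughout, $c$ and $C$ are positive constants that depend only on $\alpha$, and $A\asymp B$ means $cB\le A\le CB$.

Normalize the weights in~\eqref{eq:pi} so that the densities $\rho^*_x=w_x/(1+w_x)$ sum to $k$. This puts the Fermi level of the potential at zero. Let
\[
\theta_x=\min\{w_x,1/w_x\},\qquad\theta[x,y]=\theta_x+\dots+\theta_y.
\]
Our main result determines the spectral gap in every environment.

\begin{theorem}\label{thm:gap}
For all $n$, all $k$ and all rates with bounded bias,
\[
\Trel\asymp H:=\max_{1\le x<y\le n}\ \min\big\{\theta[1,x],\theta[y,n]\big\}\sum_{z=x}^{y-1}\frac1{r_z\theta_z}.
\]
\end{theorem}

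By Hardy's inequality~\cite{Miclo}, $H$ is up to constants the relaxation time of one walker with stationary weights $\theta_x$ and conductances $r_x\theta_x$. So the gap is again governed by a single particle, but this particle moves in the folded potential $|\log w_x|$. Unlike in the symmetric case, the answer depends strongly on $k$. For example, if the rates are elliptic, with $r_x/\ell_x=e$ on the left half of the segment and $1/e$ on the right half, then $H\asymp e^{k/2}$ for $k\le n/2$.

\begin{remark}
Let $\Gamma=\max_{x\le z\le y}\log(\min\{\theta_x,\theta_y\}/\theta_z)$ be the highest barrier of the folded potential. For elliptic rates, $ce^\Gamma\le H\le Cn^2e^\Gamma$ and $\log(1/\min\pi)\le Cn^2$. The standard comparison of $\Tmix$ with $\Trel$~\cite{LP} then gives $ce^\Gamma\le\Tmix\le Cn^4e^\Gamma$. Hence mixing is polynomial if and only if $\Gamma=O(\log n)$.
\end{remark}

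The mixing time also feels the time needed to transport mass, which is a nonlinear effect. For $\rho\in[0,1]^n$, define the \emph{heights} and the \emph{mean-field currents}
\[
h_x(\rho)=\sum_{y\le x}\rho_y,\qquad j_x(\rho)=r_x\rho_x(1-\rho_{x+1})-\ell_x\rho_{x+1}(1-\rho_x).
\]
Call $\rho$ a \emph{$k$-profile} if $\sum_x\rho_x=k$. The only $k$-profile whose currents all vanish is $\rho^*$. Let
\begin{equation}\label{eq:Tstar}
T_*=T_*(k)=\sup_{\rho\ne\rho^*}\frac{\max_x|h_x(\rho)-h_x(\rho^*)|}{\max_x|j_x(\rho)|},
\end{equation}
where the supremum is over $k$-profiles. It is the worst ratio of misplaced mass to current.

\begin{theorem}\label{thm:mix}
For all $n$, all $k$ and all elliptic rates, the exclusion process satisfies
\[
\frac{c\,T_*}{\log n}\le\Tmix\le C\,T_*\log n.
\]
If $p_x\in[\alpha,1-\alpha]$ for all $x$, the mixing time of the shuffle lies between $c\max_kT_*(k)/\log n$ and $C\max_kT_*(k)\log^2n$.
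\end{theorem}

\begin{remark}
The logarithm in the upper bound for the exclusion process is needed: for constant symmetric rates and $k=n/2$, one has $T_*\le Cn^2$ and $\Tmix\asymp n^2\log n$~\cite{Wilson}. We do not know whether the logarithm in the lower bound is needed, and we do not address cutoff.
\end{remark}

\subsection{On stationary currents and the question of Chayes and Liggett}

In the \emph{open} system on $[n]$, particles also enter at site $1$ and leave from site $n$, both at rate one. Let $\cJ$ be the stationary rate at which they pass through. Physicists have predicted, from simulations and mean-field arguments, that in a random environment $1/\cJ$ is the \emph{square root} of the time one walker needs to cross the worst barrier~\cite{TB,HS,JSI}. We prove such a law in every environment.

\begin{theorem}\label{thm:current}
For all $n$ and all elliptic rates,
\[
\cJ\asymp B^{-1/2},\qquad\text{where}\qquad B=\max_y\Big(\sum_{x\le y}w_x\Big)\Big(\sum_{x\ge y}\frac1{w_x}\Big).
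\]
\end{theorem}

Chayes and Liggett~\cite{CL} asked when the exclusion process on $\mathbb Z$ with $r_x=p_x$ and $\ell_x=1-p_{x+1}$ has a nonreversible stationary distribution. They gave sufficient conditions in each direction, which match for i.i.d.\ environments. The \emph{flux} of a stationary distribution is the mean net rate at which particles cross an edge.

\begin{corollary}\label{cor:CL}
An exclusion process on $\mathbb Z$ with elliptic rates has a stationary distribution with nonzero flux if and only if, for some $L\ge1$,
\[
\prod_{y=x+1}^{x+L}\frac{r_y}{\ell_y}\ge2\ \text{ for all }x,\qquad\text{or}\qquad\prod_{y=x+1}^{x+L}\frac{r_y}{\ell_y}\le\frac12\ \text{ for all }x.
\]
For elliptic rates of the form in~\cite{CL}, this is also equivalent to the existence of a nonreversible stationary distribution.
\end{corollary}

\section{Proof overview}

With constant rates, product measures are invariant under exchanging sites, so a particle can be carried along the segment at no cost. In a general environment every exchange changes the weight of a configuration, and these changes compound exponentially. Domination by a homogeneous process, as in~\cite{GLV,Schmid}, is of no use once the bias changes sign. We proceed in three stages:
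\begin{enumerate}
\item Moving particles: we find a random set of exchangeable sites, and move particles between them with bounded congestion.
\item Relaxation time: in $L^2$, these moves compare the variance of any function with that of a linear function.
\item Mixing time and current: in $L^1$, and for increasing functions, the same moves show that the true process transports mass at the mean-field speed, up to constants.
\end{enumerate}

\subsection{Free sites}

A Bernoulli variable is a mixture of a fair coin and of its more likely value. We call a site \emph{free} if it uses the coin. Extracting a fair coin in this way is a classical device for local limit theorems~\cite{McDonald}. The free sites are exchangeable, and between two consecutive ones the configuration is deterministic. To carry a particle across such a stretch, one only has to disturb two sites at a time, both with density bounded away from $0$ and $1$.

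This gives Lemma~\ref{lem:load}. Moving particle lemmas for bounded site disorder go back to Quastel and Yau, see~\cite{Quastel}. Here the densities may come exponentially close to both $0$ and $1$.

\subsection{From exchanges to the spectral gap}

Call a site \emph{excited} if it holds its less likely value. If the excited sites are not much denser than they typically are, we reduce to uniform measures by conditioning on the sum of two independent samples. This fails on crowded configurations, and a Poincar\'e inequality cannot ignore them. However, in a crowded configuration, removing one well-chosen excitation gains a large factor in probability. So a function of small energy puts little of its $L^2$ mass there (Lemma~\ref{lem:crowded}).

\subsection{Total influence of increasing functions}

Under a product measure with densities $\rho$, the mean of a function $g$ decreases at rate $\sum_xj_x(\rho)I_x$, where $I_x$ is the mean effect on $g$ of one jump across edge $x$. If $g$ is increasing in the heights, then all $I_x\ge0$. Lemma~\ref{lem:influence} compares $\sum_xI_x$ with the effect of lowering all heights by one.

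The semigroup preserves increasing functions, so this applies at all times, although the law of the process does not stay a product. Thus a profile with current $J$ moves down at speed of order $J$. Theorem~\ref{thm:current} follows from two explicit profiles. For Theorem~\ref{thm:mix} we descend to equilibrium along profiles whose currents are successively halved.

\section{Moving particles via free sites}\label{sec:free}

We order configurations by their heights: $\eta\le\eta'$ if $h_x(\eta)\le h_x(\eta')$ for all $x$. A function is \emph{Lipschitz} if it is $1$-Lipschitz for $\|h(\eta)-h(\eta')\|_\infty$. At edge $x$, the chain applies the maps
\begin{equation}\label{eq:maps}
h_x\mapsto\max\{h_{x-1},h_{x+1}-1\}\qquad\text{and}\qquad h_x\mapsto\min\{h_{x-1}+1,h_{x+1}\}
\end{equation}
at rates $r_x$ and $\ell_x$. These maps are monotone and commute with adding a constant to all heights. Hence $P_t$ preserves increasing functions and Lipschitz functions.

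Let $\nabla_xf$ be the value of $f$ with $(1,0)$ on edge $x$ minus its value with $(0,1)$ there. It is a function of the configuration off that edge. Functions on $\Omega$ are extended by zero to $\{0,1\}^n$. We write $\PP_\rho$ for the product measure with densities $\rho$, and also for its marginals. Directly from the definitions,
\begin{equation}\label{eq:gen}
-\E_\rho[\cL f]=\sum_xj_x(\rho)\,\E_\rho[\nabla_xf].
\end{equation}

\begin{definition}
For $\rho\in[0,1]^n$, let $\omega_x=\one\{\rho_x>1/2\}$, $m_x=\min\{\rho_x,1-\rho_x\}$ and $\theta_x=m_x/(1-m_x)$. A site $x$ is \emph{excited} in $\eta$ if $\eta_x\ne\omega_x$. It is a \emph{shore} if $\omega$ takes a different value at one of its neighbors. We call $\rho$ \emph{regular} if $m_x\ge\alpha^2/4$ at every shore.
\end{definition}

For $\rho=\rho^*$, this $\theta$ is the one in the introduction. Each of the following conditions implies regularity.
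\begin{itemize}
\item[(R1)] The odds $\rho_x/(1-\rho_x)$ at neighboring sites are within a factor $2/\alpha^2$. This holds for $\rho^*$.
\item[(R2)] The rates are elliptic and $|j_x(\rho)|\le\alpha/8$ for all $x$.
\end{itemize}
The first is immediate. For the second, suppose that $\rho_x>1/2\ge\rho_{x+1}$. Then $\rho_{x+1}(1-\rho_x)\ge\alpha/4-\alpha/8$, and both factors are at most $1/2$, so both are at least $\alpha/4$. The other case is symmetric.

\subsection{Paths between consecutive free sites}

We sample $\PP_\rho$ as follows. Independently, each site $x$ is \emph{free} with probability $2m_x$. Free sites receive fair bits, and every other site $x$ receives $\omega_x$.

Let $a<b$ and let $\zeta$ be a configuration off $[a,b]$. Extend it to $\zeta^{10}$ by putting $1$ at $a$, $0$ at $b$, and $\omega$ in between. Define $\zeta^{01}$ likewise. The probability that $a,b$ are consecutive free sites and the configuration is $\zeta^{10}$ equals
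\[
M(a,b,\zeta)=\PP_\rho(\zeta)\,m_am_b\prod_{a<y<b}(1-2m_y),
\]
and the same is true for $\zeta^{01}$.

Let $a=y_1<\dots<y_i$ be the occupied sites of $\zeta^{10}$ in $[a,b]$, and let $y_{i+1}=b$. Move the particle at $y_i$ step by step to $y_{i+1}$, then the one at $y_{i-1}$ to $y_i$, and so on. This path ends at $\zeta^{01}$ and makes exactly one jump, to the right, across each edge $x\in[a,b-1]$. Let $\xi_x(a,b,\zeta)$ be the configuration off edge $x$ at that moment. Then
\begin{equation}\label{eq:path}
f(\zeta^{10})-f(\zeta^{01})=\sum_{x=a}^{b-1}\nabla_xf\big(\xi_x(a,b,\zeta)\big).
\end{equation}

\begin{lemma}\label{lem:load}
Let $\rho\in(0,1)^n$ be regular. For every edge $x$ and every configuration $\xi$ off that edge,
\[
\sum_{a\le x<b}\ \sum_{\zeta:\ \xi_x(a,b,\zeta)=\xi}M(a,b,\zeta)\le C\,\PP_\rho(\xi).
\]
If $\omega$ is constant on $[a,x]$, the terms with this value of $a$ sum to at most $C\theta_a\PP_\rho(\xi)$. If $\omega$ is constant on $[x+1,b]$, the terms with this value of $b$ sum to at most $C\theta_b\PP_\rho(\xi)$.
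\end{lemma}

\begin{proof}
The particle that crosses edge $x$ travels from some $y\le x$ to some $y'>x$. Off the edge, the only sites of $(a,b)$ that can be excited at that moment are $y$ and $y'$. If $a<y<x$, then $\omega_y=1$ and $\omega_{y+1}=0$, so $y$ is a shore. Likewise $y'$ is a shore if $x+1<y'<b$. So we may restrict to those $a$ for which $(a,x)$ contains at most one site excited in $\xi$, that site being a shore, and similarly for $b$.

The triple $(a,b,\xi)$ determines $\zeta$. We have $M(a,b,\zeta)\le\Lambda_a\Lambda_b'\,\PP_\rho(\xi)$, where $\Lambda_x=m_x$,
\[
\Lambda_a=\frac{m_a}{\PP_\rho(\xi_a)}\prod_{a<y<x}\frac{1-2m_y}{\PP_\rho(\xi_y)}\qquad\text{for }a<x,
\]
and $\Lambda'_b$ is the mirror image. A factor in the product equals $1-\theta_y$ if $y$ is not excited, and is at most $C(1-\theta_y)$ at an excited shore. The first factor equals $\theta_a$ if $a$ is not excited, and $1$ otherwise. An excited $a$ must be one of the two excited sites nearest to $x$ on its left. Therefore
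\[
\sum_a\Lambda_a\le1+2C+C\sum_{a<x}\theta_a\prod_{a<y<x}(1-\theta_y)\le1+3C.
\]
The same holds for $\sum_b\Lambda_b'$, which proves the first claim.

Now let $\omega$ be constant on $[a,x]$. If $a=x$, then $\Lambda_a\le\theta_a$. Suppose $a<x$. If the constant is $0$, edge $a$ is crossed before edge $x$, so $\xi_a=0$. If it is $1$, edge $a$ is crossed after edge $x$, so $\xi_a=1$. In both cases $a$ is not excited, and $\Lambda_a\le C\theta_a$. The argument for $b$ is the same.
\end{proof}

The proof used regularity only for pairs of neighbors strictly between $a$ and $b$. So the lemma still holds if we append two sites $0$ and $n+1$ of density $1/2$.

\subsection{Bounds on the total influence}

\begin{lemma}\label{lem:influence}
Let $\rho\in[0,1]^n$ be regular.
\begin{enumerate}
\item Suppose $\rho\in(0,1)^n$, and set $\rho_0=\rho_{n+1}=1/2$. Every function $G$ on $\{0,1\}^{[0,n+1]}$ satisfies
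\[
\E_\rho\big[G(1,\eta,0)-G(0,\eta,1)\big]\le C\sum_{x=0}^n\E_\rho|\nabla_xG|.
\]
\item If $g$ is increasing and Lipschitz on $\{0,1\}^n$, then $\sum_{x=1}^{n-1}\E_\rho[\nabla_xg]\le C$. If instead $g$ is increasing and Lipschitz on $\Omega$, this sum is at most $C\,\PP_\rho(|\eta|=k\pm1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The left-hand side equals $4\E_\rho[G(\hat\eta)(\hat\eta_0-\hat\eta_{n+1})]$, where $\hat\eta$ is the configuration on $[0,n+1]$. The sites $0$ and $n+1$ are always free. So $\hat\eta_0-\hat\eta_{n+1}$ is the sum of $\hat\eta_a-\hat\eta_b$ over consecutive free sites $a<b$, and the left-hand side equals
\[
4\sum_{a,b,\zeta}M(a,b,\zeta)\big(G(\zeta^{10})-G(\zeta^{01})\big).
\]
Now apply~\eqref{eq:path} and Lemma~\ref{lem:load}.

(2) Fix $\eta$ and add a particle at an empty site $a$. The resulting value of $g$ is nonincreasing in $a$ and varies by at most $1$. Hence the sum of $\nabla_xg(\eta)$ over edges carrying $(0,0)$ is at most $1$. Removing a particle gives the same bound for edges carrying $(1,1)$. For $g$ on $\Omega$, these two sums vanish unless $|\eta|=k-1$ and $|\eta|=k+1$, respectively. Take expectations, and note that the event $\{\eta_x=\eta_{x+1}\}$ is independent of $\nabla_xg$. By regularity, its probability is at least $\alpha^2/8$.
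\end{proof}

\section{Estimates for conditioned product measures}\label{sec:cond}

For a $k$-profile $\rho$, let $Z_\rho=\PP_\rho(|\eta|=k)$ and $\nu_\rho=\PP_\rho(\,\cdot\mid|\eta|=k)$. Thus $\nu_{\rho^*}=\pi$. We use two classical facts about independent Bernoulli variables.
\begin{itemize}
\item The law of their sum is log-concave, and if its mean is an integer then the mean is a mode~\cite{Darroch}.
\item Their conditional laws given two values of the sum can be coupled so that one set of particles contains the other~\cite{Efron,BBKM}.
\end{itemize}

For $A\subseteq[n]$, some configuration on $A$ has probability at least $2^{-|A|}$. Since $k$ is a mode,
\begin{equation}\label{eq:mode}
\max_i\ \PP_\rho\Big(\sum_{x\notin A}\eta_x=i\Big)\le2^{|A|}Z_\rho.
\end{equation}
In particular, conditioning on $|\eta|=k$ multiplies the probability of an event that only involves the sites of $A$ by at most $2^{|A|}$.

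\begin{lemma}\label{lem:coupling}
Let $\rho,\rho'$ be $k$-profiles and $\delta=\|\rho-\rho'\|_1$. There is a coupling of $\eta\sim\nu_\rho$ and $\eta'\sim\nu_{\rho'}$ such that, for every integer $i\ge0$,
\[
\PP\big(\|h(\eta)-h(\eta')\|_\infty>2i\big)\le\frac{2(4\delta)^{i+1}}{(i+1)!}.
\]
In particular, $\|\nu_\rho-\nu_{\rho'}\|_\tv\le8\delta$.
\end{lemma}

\begin{proof}
Let $\sigma_x=\min\{\rho_x,\rho_x'\}$ if this is at most $1/2$, and $\sigma_x=\max\{\rho_x,\rho_x'\}$ otherwise. A Bernoulli variable with parameter $\rho_x$ or $\rho'_x$ can be sampled by pinning it to a fixed value with probability at most $2|\rho_x-\rho_x'|$, and otherwise using the parameter $\sigma_x$.

Sample $\eta$ and $\eta'$ independently in this way, each conditioned on having $k$ particles, and let $A,A'$ be their pinned sets. By~\eqref{eq:mode} and a union bound, each of these sets has more than $i$ elements with probability at most $(4\delta)^{i+1}/(i+1)!$.

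Condition on $A$, $A'$ and both configurations on $A\cup A'$. Elsewhere, each configuration has the law $\PP_\sigma$ conditioned on its sum, and the two sums differ by at most $|A\cup A'|$. Resample these two parts so that they are nested. Then $\eta$ and $\eta'$ differ at no more than $2|A\cup A'|$ sites. They have equally many particles, so their heights differ by at most $|A|+|A'|$.
\end{proof}

Next let $\eta,\eta'$ be \emph{independent} samples of $\nu_\rho$, and let $D=\{x:\eta_x\ne\eta_x'\}$. The weight of the pair depends only on $\eta+\eta'$. So given $\eta+\eta'$, the configuration $\eta$ occupies a uniformly random half of $D$; this symmetry is also used in~\cite{BBKM}. For $a\ne b$ it yields
\begin{equation}\label{eq:covid}
-\Cov_{\nu_\rho}(\eta_a,\eta_b)=\frac12\,\E\Big[\frac{\one\{a,b\in D\}}{|D|-1}\Big]\ge0.
\end{equation}
Also, $f(\eta)$ and $\frac12(f(\eta)+f(\eta'))$ have the same conditional mean given $\eta+\eta'$. The variance of that conditional mean is therefore at most $\frac12\Var f$, which is the simplest case of an inequality in~\cite{DKS}. Thus
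\begin{equation}\label{eq:two}
\Var_{\nu_\rho}f\le2\,\E\big[\Var(f(\eta)\mid\eta+\eta')\big].
\end{equation}

\begin{lemma}\label{lem:cov}
Let $\rho\in(0,1)^n$ be a $k$-profile, let $\chi_x=\rho_x(1-\rho_x)$, and suppose $v=\sum_x\chi_x\ge\alpha^2/32$. Then $-\Cov_{\nu_\rho}(\eta_a,\eta_b)\ge c\,\chi_a\chi_b/v$ for all $a\ne b$.
\end{lemma}

\begin{proof}
Under $\PP_\rho$, let $N=|\eta|$, $Q=N-\eta_a-\eta_b$ and $q_i=\PP_\rho(Q=i)$. We first show that $q_{k-1}\ge cZ_\rho$. Since $\E(N-k)^4\le v+3v^2$, H\"older's inequality gives $\E|N-k|\ge v/\sqrt{1+3v}\ge c$. If $q_k\ge Kq_{k-1}$ for some $K\ge2$, then $q_{k-i}\le K^{-i}$ by log-concavity, and
\[
\E|N-k|=2\E(k-N)_+\le2\E(k-Q)_+\le8/K.
\]
Hence $q_k\le Cq_{k-1}$. Symmetrically, $q_{k-2}\le Cq_{k-1}$. As $Z_\rho$ is an average of $q_{k-2},q_{k-1},q_k$, the claim follows.

For two independent samples of $\nu_\rho$, the event $\{\eta_a=\eta_b'=1,\ \eta_b=\eta_a'=0\}$ has probability $\chi_a\chi_b(q_{k-1}/Z_\rho)^2\ge c\chi_a\chi_b$. Given this event, by~\eqref{eq:mode}, any other site $x$ is excited in a given sample with probability at most $8m_xZ_\rho/q_{k-1}\le C\chi_x$. So the conditional mean of $|D|$ is at most $2+Cv\le C'v$. Apply Jensen's inequality in~\eqref{eq:covid}.
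\end{proof}

The lemma applies to $\rho^*$. Indeed, either $\rho^*$ has a shore, or $\sum_xm_x\in\{k,n-k\}$. Therefore, for $\rho^*$,
\begin{equation}\label{eq:Sigma}
\Sigma:=\theta[1,n]\ge\alpha^2/4,\qquad\text{and}\qquad\theta_x/4\le\chi_x\le\theta_x.
\end{equation}

\section{Sharp relaxation time}\label{sec:gap}

In this section we assume bounded bias and take $\rho=\rho^*$. Fix $f:\Omega\to\mathbb R$ and define $d_x\ge0$ by $d_x^2=\E_\rho[(\nabla_xf)^2]/Z_\rho$. The Dirichlet form of $f$ is
\begin{equation}\label{eq:dirichlet}
\mathcal E(f)=\sum_xr_x\rho_x(1-\rho_{x+1})\,d_x^2\asymp\sum_xr_x\theta_xd_x^2.
\end{equation}
Let $x_0$ be a median of $\theta$, so that $\theta[1,x_0]$ and $\theta[x_0,n]$ are both at least $\Sigma/2$. Let $u_a$ be the sum of $d_x$ over the edges between $a$ and $x_0$. Our aim is the following bound.

\begin{proposition}\label{prop:var}
We have $\Var_\pi f\le C\,\cV$, where $\cV=\sum_a\theta_au_a^2$.
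\end{proposition}

The proof uses a large parameter $K\ge64/\alpha^2$. The constants $c,C$ do not depend on it.

\subsection{The cost of exchanging two free sites}

Let $F$ be the set of free sites, and condition the pair $(F,\eta)$ on $|\eta|=k$. Then $\eta\sim\pi$. Write $\Ex(\eta)$ for the set of excited sites, and $\eta^{ab}$ for $\eta$ with the values at $a$ and $b$ exchanged. The two conditional laws are simple.
\begin{itemize}
\item Given $F$, the law of $\eta$ is invariant under permutations of $F$.
\item Given $\eta$, we can write $F=\Ex(\eta)\cup F_0$, where $F_0$ contains each site $x$ independently with probability $\theta_x$.
\end{itemize}
Let $q_x=\PP(x\in F\mid\eta)$ and $z=\sum_{x:\eta_x=1}|\eta_x-\rho_x|$. Since $|\eta|=\sum_x\rho_x$, we have
\begin{equation}\label{eq:balance}
z=\sum_{x:\eta_x=0}|\eta_x-\rho_x|,\qquad z\ge\frac\Sigma4,\qquad|\eta_x-\rho_x|\le q_x\le2|\eta_x-\rho_x|.
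\end{equation}

Let $\|\cdot\|_F$ be the $L^2$ norm given $F$. If edge $x$ lies between consecutive free sites $a<b$, set
\[
d_x(F)=\big\|\one\{\eta_a\ne\eta_b\}\,\nabla_xf(\xi_x(a,b,\zeta))\big\|_F,
\]
where $\zeta$ is the restriction of $\eta$ to the complement of $[a,b]$. Otherwise set $d_x(F)=0$. The exchange of any $a<b$ in $F$ is a product of exchanges of consecutive free sites in $[a,b]$, each used at most twice. Each of these preserves the law given $F$, so~\eqref{eq:path} gives
\begin{equation}\label{eq:exchange}
\|f(\eta^{ab})-f(\eta)\|_F\le2\sum_{x=a}^{b-1}d_x(F).
\end{equation}
By Lemma~\ref{lem:load},
\begin{equation}\label{eq:dF}
\E[d_x(F)^2]\le Cd_x^2,\qquad\E\big[d_x(F)^2\,\one\{a=\max(F\cap[1,x])\}\big]\le C\theta_ad_x^2,
\end{equation}
where the second bound requires $\omega$ to be constant on $[a,x]$. Its mirror image also holds.

\subsection{Crowded configurations}

\begin{definition}
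A set $A\subseteq[n]$ is \emph{$K$-sparse} if $|A\cap[1,x]|\le K\theta[1,x]$ and $|A\cap[x,n]|\le K\theta[x,n]$ for all $x$. A configuration $\eta$ is \emph{crowded} if $\Ex(\eta)$ is not $K$-sparse.
\end{definition}

Let $A$ be $F_0$, or $\Ex(\eta)$ with $\eta\sim\pi$. By~\eqref{eq:mode}, $\PP(S\subseteq A)\le\prod_{x\in S}2\theta_x$ for every set $S$. If $A$ is not $K$-sparse, then for some $i\ge1$ it has $i$ points in the longest prefix, or the longest suffix, of $\theta$-mass less than $i/K$. Hence
\begin{equation}\label{eq:sparse}
\PP(A\text{ is not $K$-sparse})\le2\sum_{i\ge1}\frac{(2i/K)^i}{i!}\le\frac CK.
\end{equation}
The next lemma is a version of this bound weighted by $f^2$.

\begin{lemma}\label{lem:crowded}
We have $\pi(f^2\one_{\rm crowded})\le\dfrac CK\,\pi(f^2)+CK\cV$.
\end{lemma}

\begin{proof}
Define the two \emph{ends} $O=\{x:\theta[1,x]<1/K\}$ and $O'=\{x:\theta[x,n]<1/K\}$. By~\eqref{eq:Sigma}, the remaining sites form an interval $I=[e,e']$ that contains $x_0$. An end contains no shore, so $\omega$ is constant on each end. Let $\cA=\cA(F)$ consist of $F\cap I$ and the two \emph{innermost} points $\max(F\cap O)$ and $\min(F\cap O')$, when they exist.

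\medskip\noindent\emph{Exchanges within $\cA$ are cheap.}
Let $U$ be the sum of $d_x(F)$ over the edges between $\min\cA$ and $\max\cA$. Split this sum at $e$ and $e'$, and decompose the outer parts according to the innermost points. Minkowski's inequality and~\eqref{eq:dF} give
\begin{equation}\label{eq:U}
\E[U^2]\le C(u_e+u_{e'})^2+C\sum_{a\in O\cup O'}\theta_au_a^2\le CK\cV.
\end{equation}
The last step holds because $u_a$ grows away from $x_0$, and $\theta[1,e],\theta[e',n]\ge1/K$.

\medskip\noindent\emph{Choosing an excitation to remove.}
We define weights $\psi_F$ on $\cA$, extended by zero elsewhere. An innermost point has weight $1$. For $a\in F\cap I$, let
\[
\beta_F(a)=2^{\,|F\cap I\cap[1,a]|-K\theta[1,a]},\qquad\psi^{\to}_F(a)=\frac{\beta_F(a)}{1+\sum_{b\in F\cap I}\beta_F(b)}.
\]
Define $\psi_F^\leftarrow$ by reflection, and set $\psi_F=\psi_F^\to+\psi_F^\leftarrow$ on $F\cap I$. The total weight is at most $4$. For $v\in\{0,1\}$, let $\phi_v$ be the fraction of sites $b\in\cA$ with $\eta_b=v$. Put
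\[
X=\sum_{a\in\cA}\psi_F(a)\,\phi_{\omega_a},\qquad Y=\sum_{a\in\cA}\psi_F(a)\,\one\{\eta_a=\omega_a\}.
\]
For $a,b\in\cA$, the exchange of $a$ and $b$ maps $\{\eta_b=\omega_a\}$ onto $\{\eta_a=\omega_a\}$. So~\eqref{eq:exchange} gives
\[
\E[f^2\one\{\eta_b=\omega_a\}\mid F]\le2\,\E[f^2\one\{\eta_a=\omega_a\}\mid F]+8U^2.
\]
Averaging over $b\in\cA$ and summing against $\psi_F(a)$, we get
\begin{equation}\label{eq:XY}
\E[f^2X]\le2\,\E[f^2Y]+32\,\E[U^2].
\end{equation}
By~\eqref{eq:U} and~\eqref{eq:XY}, it suffices to show that $\E[Y\mid\eta]\le8/K$ for all $\eta$, and that $\E[X\mid\eta]\ge c$ for crowded $\eta$.

\medskip\noindent\emph{Upper bound on $Y$.}
Given $\eta$, a site $a$ that is not excited is free with probability $\theta_a$, independently of the other sites. So $\E[Y\mid\eta]\le\E[\sum_a\theta_a\psi_{F\cup\{a\}}(a)\mid\eta]$. We bound the inner sum for every $F$. The ends contribute at most $2/K$. For $a\in I$,
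\[
\beta_{F\cup\{a\}}(a)\le2\Big(2^{-K\theta[1,a]}+\sum_{b\in F\cap I,\ b<a}\beta_F(b)\,2^{-K\theta[b+1,a]}\Big).
\]
Comparison with an integral gives $\sum_{a>b}\theta_a2^{-K\theta[b+1,a]}\le1/(K\ln2)$ for every $b\ge0$. Adding $a$ to $F$ can only increase the denominator of $\psi^\to$. Hence $\sum_{a\in I}\theta_a\psi^\to_{F\cup\{a\}}(a)\le2/(K\ln2)$, and the same holds for $\psi^\leftarrow$. The total is at most $8/K$.

\medskip\noindent\emph{Lower bound on $X$.}
Fix $\eta$. Call $v\in\{0,1\}$ \emph{visible} if no excited site $x\in O\cup O'$ has $\eta_x=v$. Let $N_v$ count the sites $x\in F\cap I$ with $\eta_x=v$. Then $N_0$ and $N_1$ are independent, and each is a sum of independent Bernoulli variables. If $v$ is visible,~\eqref{eq:balance} and~\eqref{eq:Sigma} give $\E N_v\ge z-2/K\ge z/2\ge c$. By the Paley--Zygmund inequality, $N_v\ge z/4$ with probability at least $c$. Also $\E|F|\le4z$. By Markov's inequality, there is thus an event of probability at least $c$ on which $\phi_v\ge c$ for every visible $v$.

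Work on this event, and let $\eta$ be crowded. There are three cases.
\begin{enumerate}
\item No site in the ends is excited. Then both values are visible. Since $\Ex(\eta)\subseteq F\cap I$ is not $K$-sparse, some $\beta_F(a)$, or its reflected version, exceeds $1$. So the total weight is at least $1/2$, and $X\ge c$.
\item The ends contain excited sites, and $\omega$ has the same value $v$ at all of them. Then $v$ is visible, and some innermost point $a$ has $\omega_a=v$. So $X\ge\phi_v\ge c$.
\item Both ends contain excited sites, and $\omega$ differs on the two ends. Then $X\ge\phi_0+\phi_1=1$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of the relaxation time bound}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:var}}}]
We may assume $\pi(f)=0$. Let $\eta,\eta'$ be independent samples of $\pi$. Their sum determines $D$ and $\Ex(\eta)\cup\Ex(\eta')$. Call the sum \emph{good} if this union is $2K$-sparse, and either $D=\emptyset$ or $|D|\ge\Sigma/K$.

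\medskip\noindent\emph{Sums that are not good.}
Fix $\eta$. The event $0<|D|<\Sigma/K$ requires $\Sigma>K$. If $\eta'$ had law $\PP_\rho$, then $|D|$ would have mean $2z$ and variance at most $2z$, so the event would have probability at most $2/z\le8/\Sigma$. Since $k$ is a mode, Chebyshev's inequality also gives $Z_\rho\ge c/\sqrt\Sigma$. So for $\eta'\sim\pi$ the event has probability at most $C/\sqrt K$. Together with~\eqref{eq:sparse} for $\eta'$ and Lemma~\ref{lem:crowded}, this gives
\begin{equation}\label{eq:notgood}
\E[f(\eta)^2\one_{\text{not good}}]\le\pi(f^2\one_{\rm crowded})+\frac C{\sqrt K}\pi(f^2)\le\frac C{\sqrt K}\pi(f^2)+CK\cV.
\end{equation}

\medskip\noindent\emph{Good sums.}
The chain that exchanges every pair of sites in $D$ at rate one has spectral gap at least $|D|$~\cite{DS}. Since $D\subseteq\Ex(\eta)\cup\Ex(\eta')$, we obtain
\begin{equation}\label{eq:good}
\E\big[\one_{\rm good}\Var(f(\eta)\mid\eta+\eta')\big]\le\frac K\Sigma\,\E\sideset{}{'}\sum_{a<b}\one\{a,b\in D\}\big(f(\eta^{ab})-f(\eta)\big)^2,
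\end{equation}
where the sum is over the pairs for which $\Ex(\eta)\cup\{a,b\}$ is $2K$-sparse. Take $K$ so large that the bound in~\eqref{eq:sparse} is at most $1/2$. For such a pair,~\eqref{eq:mode}, \eqref{eq:balance} and~\eqref{eq:sparse} for $F_0$ give
\[
\PP(a,b\in D\mid\eta)\le4q_aq_b\le8\,\PP(a,b\in F,\ F\text{ is $3K$-sparse}\mid\eta).
\]
Define $u_a(F)$ like $u_a$, with $d_x(F)$ in place of $d_x$. By~\eqref{eq:exchange}, the right-hand side of~\eqref{eq:good} is at most
\[
\frac{CK}\Sigma\,\E\Big[\one\{F\text{ is $3K$-sparse}\}\,|F|\sum_{a\in F}u_a(F)^2\Big].
\]
For $t\ge0$, the set $\{a:u_a(F)^2>t\}$ is a disjoint union of a prefix and a suffix. So a $3K$-sparse $F$ satisfies $\sum_{a\in F}u_a(F)^2\le3K\sum_a\theta_au_a(F)^2$, as well as $|F|\le3K\Sigma$. Finally, $\E[u_a(F)^2]\le Cu_a^2$ by Minkowski's inequality and~\eqref{eq:dF}. So~\eqref{eq:good} is at most $CK^3\cV$.

Combining this with~\eqref{eq:two} and~\eqref{eq:notgood} gives $\pi(f^2)\le CK^{-1/2}\pi(f^2)+CK^3\cV$. Now choose $K$ large in terms of $\alpha$.
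\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:gap}}}]
\emph{Upper bound.} The weighted Hardy inequality~\cite{Miclo} states that
\[
\sum_{a<x_0}\theta_a\Big(\sum_{x=a}^{x_0-1}d_x\Big)^2\le4\max_{a<x_0}\Big(\theta[1,a]\sum_{x=a}^{x_0-1}\frac1{r_x\theta_x}\Big)\sum_{x<x_0}r_x\theta_xd_x^2.
\]
The maximum is at most $H$, because $\theta[1,a]\le\theta[x_0,n]$ for $a<x_0$. The same argument applies to the right of $x_0$. So $\cV\le CH\mathcal E(f)$ by~\eqref{eq:dirichlet}, and Proposition~\ref{prop:var} gives $\Trel\le CH$.

\medskip\noindent\emph{Lower bound.} Let $x<y$ attain $H$, and let $R=\sum_{z=x}^{y-1}(r_z\theta_z)^{-1}$. Let $\varphi:[n]\to\mathbb R$ decrease by $(r_z\theta_z)^{-1}$ across each edge $z\in[x,y-1]$, be constant across the other edges, and satisfy $\sum_a\chi_a\varphi_a=0$. Take $f=\sum_a\varphi_a\eta_a$ on $\Omega$. By~\eqref{eq:mode}, $d_z^2\le4(\varphi_z-\varphi_{z+1})^2$, so $\mathcal E(f)\le CR$. Since $|\eta|$ is constant, Lemma~\ref{lem:cov} gives
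\[
\Var_\pi f=-\sum_{a<b}\Cov_\pi(\eta_a,\eta_b)(\varphi_a-\varphi_b)^2\ge c\sum_a\chi_a\varphi_a^2.
\]
We have $|\varphi|\ge R/2$ on all of $[1,x]$ or on all of $[y,n]$. Hence $\Var_\pi f\ge cHR$, and $\Trel\ge cH$.
\end{proof}

\section{Mixing time via descending profiles}\label{sec:mix}

From now on the rates are elliptic. Exchanging particles with holes, or reflecting the segment, changes neither $\Tmix$ nor $T_*$. So we may assume $k\le n/2$. Let $\wedge$ and $\vee$ be the maximal and minimal configurations, so that $h_x(\wedge)=\min\{x,k\}$. We first record that
\begin{equation}\label{eq:Tlower}
T_*\ge k/2\qquad\text{and}\qquad T_*\ge cH.
\end{equation}
For the first bound, test~\eqref{eq:Tstar} on $\wedge$ and $\vee$. For the second, test it on $\rho^*_a+t\chi_a\varphi_a$ as $t\downarrow0$, with $\chi$ and $\varphi$ as in the last proof. Its currents are at most $Ct$ in absolute value, while the numerator equals $\frac t2\sum_a\chi_a|\varphi_a|\ge ctH$.

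\subsection{Profiles of constant current}

For $J>0$, let $\rho^J$ maximize $\sum_xh_x(\rho)$ over the $k$-profiles with $j_x(\rho)\le J$ for all $x$. Let $\nu^J=\nu_{\rho^J}$ and $\Delta(J)=\max_x(h_x(\rho^J)-h_x(\rho^*))$.

\begin{lemma}\label{lem:profile}
The following hold for every $J>0$.
\begin{enumerate}
\item Every $k$-profile $\rho$ with $\max_xj_x(\rho)\le J$ satisfies $h(\rho)\le h(\rho^J)$.
\item We have $0\le j_x(\rho^J)\le J$ for all $x$. For some $0\le a\le b\le n$, the profile $\rho^J$ equals $1$ on $[1,a]$, lies in $(0,1)$ on $[a+1,b]$, and equals $0$ on $[b+1,n]$. Moreover $j_x(\rho^J)=J$ for $a<x<b$.
\item For some $x_1$, we have $\rho^J\ge\rho^*$ on $[1,x_1]$ and $\rho^J\le\rho^*$ on $[x_1+1,n]$. Hence $\|\rho^J-\rho^*\|_1=2\Delta(J)\le2T_*J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The current $j_x$ is strictly increasing in $\rho_x$ and strictly decreasing in $\rho_{x+1}$. As a function of the heights, it is therefore decreasing in $h_{x\pm1}$. So the constraint set is closed under pointwise maxima of heights, which proves (1).

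If $j_x<J$, $\rho_x<1$ and $\rho_{x+1}>0$, then $h_x$ can be raised slightly within the constraint set. So at every edge of $\rho^J$ we have $j_x=J$, or $\rho_x=1$, or $\rho_{x+1}=0$. In each case $j_x\ge0$. It follows that $\rho_{x+1}=1$ forces $\rho_x=1$, and that $\rho_x=0$ forces $\rho_{x+1}=0$. This proves (2).

Finally, $j_x(\rho^J)\ge0=j_x(\rho^*)$. So $\rho^J_x\le\rho_x^*$ forces $\rho^J_{x+1}\le\rho^*_{x+1}$, which proves (3).
\end{proof}

For an integer $s\ge0$, let $S^s\eta\in\Omega$ be the configuration with heights $\min\{h(\eta)+s,h(\wedge)\}$. The next lemma says that lowering $\nu^J$ by one level takes time $O(1/J)$.

\begin{lemma}\label{lem:descent}
For $0<J\le\alpha/8$ and $s\ge0$, there is a probability measure $\bar\nu$ on $\Omega$ such that every increasing $g$ satisfies
\[
\nu^J(g\circ S^{s+1})-\nu^J(g\circ S^s)\le-\frac CJ\,\bar\nu(\cL g).
\]
\end{lemma}

\begin{proof}
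Let $a,b$ be as in Lemma~\ref{lem:profile}. By (R2), $\rho^J$ is regular, and in particular $a<b$. Let $\hat\rho$ be its restriction to $[a+1,b]$, with two appended sites $a$ and $b+1$ of density $1/2$. Let $\hat\nu$ be $\PP_{\hat\rho}$ conditioned on having $k-a+1$ particles. Since $k$ is a mode for $\rho^J$, the conditioning event has probability $\hat Z\le Z_{\rho^J}$.

For $\hat\eta$ in the support of $\hat\nu$, put
\[
\hat h_x=a+s+\sum_{y=a}^x\hat\eta_y\qquad\text{for }a\le x\le b.
\]
Then $\hat h_a\ge a$ and $\hat h_b\ge k$. So there is a configuration $\Pi\hat\eta\in\Omega$ whose height is $\min\{\hat h_x,h_x(\wedge)\}$ for $x\in[a,b]$, and $h_x(\wedge)$ for $x\notin(a,b)$. For $\eta$ in the support of $\nu^J$, identified with its restriction to $[a+1,b]$, we have $\Pi(1,\eta,0)=S^{s+1}\eta$ and $\Pi(0,\eta,1)=S^s\eta$. Let $G=g\circ\Pi$, extended by zero. Then $\nabla_aG=\nabla_bG=0$, and $\nabla_xG\ge0$ for $a<x<b$.

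Let $\Phi$ be one of the maps~\eqref{eq:maps} at an edge $x$. If $a<x<b$, monotonicity gives $\Phi\Pi\hat\eta\le\Pi\Phi\hat\eta$. Otherwise the height of $\Pi\hat\eta$ at $x$ is maximal, so $\Phi\Pi\hat\eta\le\Pi\hat\eta$. Hence $(\cL g)\circ\Pi\le\hat\cL G$, where $\hat\cL$ uses only the edges $a<x<b$. Let $\bar\nu$ be the image of $\hat\nu$ under $\Pi$. By~\eqref{eq:gen} and Lemma~\ref{lem:influence}(1),
\[
-\bar\nu(\cL g)\ge\frac J{\hat Z}\sum_{a<x<b}\E_{\hat\rho}[\nabla_xG]\ge cJ\,\frac{Z_{\rho^J}}{\hat Z}\Big(\nu^J(g\circ S^{s+1})-\nu^J(g\circ S^s)\Big).\qedhere
\]
\end{proof}

\subsection{Proof of the mixing time bound}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:mix}}}]
Write $\osc g=\max g-\min g$. By submultiplicativity~\cite{LP},
\begin{equation}\label{eq:osc}
\osc(P_tg)\le2^{-\lfloor t/\Tmix\rfloor}\osc g.
\end{equation}

\noindent\emph{Lower bound.} By Lemma~\ref{lem:profile}(1) and reflection, it suffices to show that $\Delta(J)/J\le C\Tmix\log n$ for every $J>0$. Let $\Delta=\Delta(J)$ and $\delta=\rho^J-\rho^*$. Let $g=h_{x_1}$, with $x_1$ as in Lemma~\ref{lem:profile}(3). Along the profiles $\rho^*+\tau\delta$ with $0\le\tau<1$,
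\[
\frac d{d\tau}\,\nu_{\rho^*+\tau\delta}(g)=\sum_a\frac{\delta_a}{\chi_a}\Cov(g,\eta_a)=-\sum_{a\le x_1<b}\Cov(\eta_a,\eta_b)\Big(\frac{|\delta_a|}{\chi_a}+\frac{|\delta_b|}{\chi_b}\Big),
\]
where $\chi$ and the covariances refer to the current profile. This is nonnegative by~\eqref{eq:covid}. For $\tau\le1/2$, each $\chi_x$ is at least half its value at $\rho^*$. So Lemma~\ref{lem:cov} applies, and the derivative is at least $c\Delta$. Therefore $\nu^J(g)-\pi(g)\ge c\Delta$.

The function $P_tg$ is increasing and Lipschitz. If $J\le\alpha/8$, then~\eqref{eq:gen}, Lemma~\ref{lem:influence}(2) and the fact that $k$ is a mode give $-\frac d{dt}\nu^J(P_tg)\le CJ$. If $J>\alpha/8$, the same bound follows from $|\cL g|\le1$. With Lemma~\ref{lem:coupling} and~\eqref{eq:osc}, we get
\[
c\Delta-CJt\le\nu^J(P_tg)-\pi(P_tg)\le16\Delta\cdot k\,2^{-\lfloor t/\Tmix\rfloor}.
\]
Taking $t=c\Delta/(2CJ)$ proves the claim. In particular, $T_*$ is finite.

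\medskip\noindent\emph{Upper bound from the extremal states.}
Let $\eps=1/300$, $J_i=2^{-i}\alpha/8$ and $\nu_i=\nu^{J_i}$. Let $i_*$ be the first $i\ge0$ with $T_*J_i\le\eps$. For a large absolute constant $A$, set
\[
s_0=k,\qquad s_i=\min\big\{k,\ 2\lceil A(1+T_*J_i)\rceil\big\}\quad\text{for }1\le i\le i_*.
\]
Let $g$ be increasing. Since $S^k\eta=\wedge$ for all $\eta$, we have $g(\wedge)=\nu_0(g\circ S^{s_0})$. By Lemma~\ref{lem:profile}(3), $\|\rho^{J_{i-1}}-\rho^{J_i}\|_1\le6T_*J_i$. So for $A\ge48e$, Lemma~\ref{lem:coupling} gives
\[
\nu_{i-1}(g)\le\nu_i(g\circ S^{s_i})+2^{-A(1+T_*J_i)}\osc g,\qquad\nu_{i_*}(g)\le\pi(g)+16\eps\osc g.
\]
For $1\le i\le i_*$, the numbers $T_*J_i$ form a geometric sequence above $\eps/2$. So the errors in the first inequality sum to at most $\eps\osc g$ once $A$ is large.

Now bound each difference $\nu_i(g\circ S^{s_i})-\nu_i(g)$ by $s_i$ applications of Lemma~\ref{lem:descent}, and add up. We obtain a probability measure $\bar\nu$, not depending on $g$, such that
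\begin{equation}\label{eq:master}
g(\wedge)-\pi(g)\le-T_1\,\bar\nu(\cL g)+17\eps\osc g,\qquad T_1=C\sum_{i=0}^{i_*}\frac{s_i}{J_i}.
\end{equation}
The term $i=0$ is at most $CT_*$ by~\eqref{eq:Tlower}. The others are at most $C\min\{k/J_i,T_*\}$. Those with $T_*J_i\ge k$ sum to at most $CT_*$, and only $O(\log n)$ terms remain. So $T_1\le CT_*\log n$.

Apply~\eqref{eq:master} to $P_tg$ and average over $t\in[0,t_1]$, where $t_1=T_1/\eps$. Since $P_tg(\wedge)=\max P_tg$ is nonincreasing in $t$,
\[
P_{t_1}g(\wedge)-\pi(g)\le\eps\big(\bar\nu(g)-\bar\nu(P_{t_1}g)\big)+17\eps\osc g\le18\eps\osc g.
\]
By reversibility, $P_{t_1}(\wedge,\eta)/\pi(\eta)=P_{t_1}(\eta,\wedge)/\pi(\wedge)$, which is increasing in $\eta$. So the total variation distance is attained on an increasing set, and $\|P_{t_1}(\wedge,\cdot)-\pi\|_\tv\le18\eps$. By reflection, the same holds from $\vee$.

\medskip\noindent\emph{Upper bound from all states.}
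Run the chain from all initial states with the same maps~\eqref{eq:maps}. All copies agree once the extremal ones, $\eta^\wedge_t$ and $\eta_t^\vee$, do. At time $t_1$, accept the state $\eta$ of the upper copy with probability $\min\{1,\pi(\eta)/P_{t_1}(\wedge,\eta)\}$, and treat the lower copy likewise. The event $\mathcal G$ that both are accepted has probability at least $1-36\eps$. Restricted to $\mathcal G$, the law of each copy at time $t_1$ is at most $\pi$.

Let $f=\sum_x(h_x-\pi(h_x))$, so that $|f|\le n^2$. Then
\[
\PP\big(\mathcal G,\ \eta^\wedge_{t_1+t}\ne\eta^\vee_{t_1+t}\big)\le\E\big[\one_{\mathcal G}\big(P_tf(\eta^\wedge_{t_1})-P_tf(\eta^\vee_{t_1})\big)\big]\le2\pi(|P_tf|)\le2n^2e^{-t/\Trel}.
\]
Hence $\Tmix\le t_1+C\Trel\log n$. By Theorem~\ref{thm:gap} and~\eqref{eq:Tlower}, this is at most $CT_*\log n$.

\medskip\noindent\emph{The shuffle.}
Each exclusion process is a projection of the shuffle, which gives the lower bound. Two shuffles driven by the same updates agree as soon as their $n-1$ projections do. By~\eqref{eq:osc} applied to $f$, the $k$-th projections differ at time $t$ with probability at most $n^22^{-\lfloor t/\Tmix(k)\rfloor}$, where $\Tmix(k)$ is the mixing time with $k$ particles. A union bound over $k$ completes the proof.
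\end{proof}

\section{Stationary currents}\label{sec:current}

For the open system, set $j_0(\rho)=1-\rho_1$ and $j_n(\rho)=\rho_n$.

\begin{lemma}\label{lem:open}
If $\rho\in(0,1)^n$ is regular and $j_x(\rho)\ge0$ for $0\le x\le n$, then
\[
c\min_{0\le x\le n}j_x(\rho)\le\cJ\le C\max_{0\le x\le n}j_x(\rho).
\]
\end{lemma}

\begin{proof}
Encode the open system by integer heights $(h_0,\dots,h_n)$ with $\eta_x=h_x-h_{x-1}$. Entry is the map $h_0\mapsto h_1-1$, and exit is the map $h_n\mapsto h_{n-1}$. Like the maps~\eqref{eq:maps}, these are monotone and commute with adding constants. Let $g_t(h)$ be the mean of $h_0$ at time $t$, starting from $h$. Then $g_t$ is increasing, $g_t(h+1)=g_t(h)+1$, and $-g_t(h)/t\to\cJ$ as $t\to\infty$.

Start from $h(\eta)$ with $\eta\sim\PP_\rho$, and let $G(\eta_0,\eta,\eta_{n+1})=g_t(\eta_0+h(\eta))$. Then $\nabla_0G$ and $\nabla_nG$ are the drops in $g_t$ caused by an entry and by an exit, and both lie in $[0,1]$. As in~\eqref{eq:gen},
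\[
-\frac d{dt}\E_\rho[g_t]=\sum_{x=0}^nj_x(\rho)\,\E_\rho[\nabla_xG].
\]
All the terms $\E_\rho[\nabla_xG]$ are nonnegative, and $G(1,\eta,0)-G(0,\eta,1)=1$. By the two parts of Lemma~\ref{lem:influence}, their sum lies between $c$ and $C$. Integrate over $t$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:current}}}]
Let $W_x=\sum_{y\le x}w_y$ and $R_x=\sum_{y\ge x}1/w_y$, so that $1\le W_xR_x\le B$. We use profiles with odds $\lambda_x=w_xz_x$, for which
\begin{equation}\label{eq:jz}
j_x=\frac{r_xw_x(z_x-z_{x+1})}{(1+\lambda_x)(1+\lambda_{x+1})}\quad\text{for }1\le x<n,\qquad j_0=\frac1{1+\lambda_1},\qquad j_n=\frac{\lambda_n}{1+\lambda_n}.
\end{equation}
The ratios $W_{x+1}/W_x$ and $R_x/R_{x+1}$ lie in $[1,2/\alpha]$. So both profiles below satisfy (R1) and have nonnegative currents, and Lemma~\ref{lem:open} applies to them.

\medskip\noindent\emph{Lower bound.} Take $z_x=R_x/\sqrt B+\sqrt B/W_x$. Then $z_x\le2\sqrt B/W_x$, so
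\[
w_x(z_x-z_{x+1})=\frac1{\sqrt B}\Big(1+\frac{Bw_xw_{x+1}}{W_xW_{x+1}}\Big)\ge\frac{1+\lambda_x\lambda_{x+1}/4}{\sqrt B}.
\]
As $\lambda_x\asymp\lambda_{x+1}$, we have $(1+\lambda_x)(1+\lambda_{x+1})\le C(1+\lambda_x\lambda_{x+1})$. Also $\lambda_1\le2\sqrt B$ and $\lambda_n\ge1/\sqrt B$. So all the currents in~\eqref{eq:jz} are at least $c/\sqrt B$.

\medskip\noindent\emph{Upper bound.} Choose $y$ with $W_yR_y=B$. Take $z_x=\sqrt B/W_x$ for $x\le y$ and $z_x=R_x/\sqrt B$ for $x\ge y$; the two formulas agree at $y$. For $y\le x<n$, we have $j_x\le w_x(z_x-z_{x+1})=1/\sqrt B$. For $1\le x<y$,
\[
j_x\le\frac{w_x(z_x-z_{x+1})}{\lambda_x\lambda_{x+1}}=\frac1{w_{x+1}}\Big(\frac1{z_{x+1}}-\frac1{z_x}\Big)=\frac1{\sqrt B}.
\]
Finally, $j_0\le1/\lambda_1=1/\sqrt B$ and $j_n\le\lambda_n=1/\sqrt B$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:CL}}}]
Define $W_x$ and $R_x$ by sums over half-lines, and let $B_\infty=\sup_xW_xR_x$. This is the supremum of $B$ over finite intervals. We claim that a stationary distribution with positive flux exists if and only if $B_\infty<\infty$.

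Suppose $B_\infty<\infty$. By Theorem~\ref{thm:current}, the stationary distribution of the open system on $[-m,m]$ has flux at least $c/\sqrt{B_\infty}$. Any subsequential limit as $m\to\infty$ is stationary on $\mathbb Z$~\cite[Proposition I.2.14]{Liggett}, and its flux obeys the same bound.

Conversely, run the process on $\mathbb Z$ from a stationary distribution. Let the height at an edge go down by one at each jump to the right across it, and up by one at each jump to the left. On a finite interval, start the open system from the same heights and use the same updates at interior edges. At the two boundary edges, let it attempt an entry or exit whenever the process on $\mathbb Z$ attempts a jump to the right, and also at independent times that bring the rate up to one. Such an attempt sets the boundary height to its lowest possible value. So the heights of the open system stay below those of the process on $\mathbb Z$. The flux is therefore at most $\cJ\le C/\sqrt B$ for every interval, which proves the claim.

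If $B_\infty<\infty$, then $W_x\le B_\infty w_x$, so $W_{x-1}\le(1-1/B_\infty)W_x$. Hence $w_x\le B_\infty(1-1/B_\infty)^Lw_{x+L}$, and for large $L$ we have $w_{x+L}\ge2w_x$ for all $x$. Conversely, this last property and ellipticity bound $W_x/w_x$ and $w_xR_x$ by geometric series. So positive flux is possible exactly under the first condition of the corollary. By reflection, negative flux is possible exactly under the second.

Reversible distributions have zero flux. For the rates of~\cite{CL}, Theorem~1 of that paper shows that every extremal stationary distribution with zero flux is reversible. So if all fluxes vanish, every stationary distribution is a mixture of reversible ones, and is itself reversible.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BBHM} I.~Benjamini, N.~Berger, C.~Hoffman and E.~Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357, 2005.

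\bibitem{BMRS} P.~Bhakta, S.~Miracle, D.~Randall and A.~P.~Streib. Mixing times of Markov chains for self-organizing lists and biased permutations. In \emph{Proc. SODA}, 2013.

\bibitem{BBKM} E.~Broman, T.~van de Brug, W.~Kager and R.~Meester. Stochastic domination and weak convergence of conditioned Bernoulli random vectors. \emph{ALEA} 9, 2012.

\bibitem{Caputo} P.~Caputo. Spectral gap inequalities in product spaces with conservation laws. \emph{Adv. Stud. Pure Math.} 39, 2004.

\bibitem{CLR} P.~Caputo, T.~M.~Liggett and T.~Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23, 2010.

\bibitem{CL} L.~Chayes and T.~M.~Liggett. One dimensional nearest neighbor exclusion processes in inhomogeneous and random environments. \emph{J. Stat. Phys.} 129, 2007.

\bibitem{Darroch} J.~N.~Darroch. On the distribution of the number of successes in independent trials. \emph{Ann. Math. Statist.} 35, 1964.

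\bibitem{DKS} A.~Dembo, A.~Kagan and L.~A.~Shepp. Remarks on the maximum correlation coefficient. \emph{Bernoulli} 7, 2001.

\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

\bibitem{Efron} B.~Efron. Increasing properties of P\'olya frequency functions. \emph{Ann. Math. Statist.} 36, 1965.

\bibitem{GLV} R.~Gheissari, H.~Lee and E.~Vigoda. Mixing of general biased adjacent transposition chains. arXiv preprint, 2025.

\bibitem{GZ} G.~Greaves and H.~Zhu. Spectral gap of biased adjacent-transposition chains. arXiv:2603.26303, 2026.

\bibitem{HS} R.~J.~Harris and R.~B.~Stinchcombe. Disordered asymmetric simple exclusion process: mean-field treatment. \emph{Phys. Rev. E} 70, 2004.

\bibitem{JSI} R.~Juh\'asz, L.~Santen and F.~Igl\'oi. Partially asymmetric exclusion processes with sitewise disorder. \emph{Phys. Rev. E} 74, 2006.

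\bibitem{LL} C.~Labb\'e and H.~Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.} 47, 2019.

\bibitem{Lacoin} H.~Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44, 2016.

\bibitem{LY} H.~Lacoin and S.~Yang. Mixing time for the asymmetric simple exclusion process in a random environment. \emph{Ann. Appl. Probab.} 34, 2024.

\bibitem{LP16} D.~A.~Levin and Y.~Peres. Mixing of the exclusion process with small bias. \emph{J. Stat. Phys.} 165, 2016.

\bibitem{LP} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.

\bibitem{Liggett} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{McDonald} D.~R.~McDonald. On local limit theorem for integer-valued random variables. \emph{Theory Probab. Appl.} 24, 1979.

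\bibitem{Miclo} L.~Miclo. An example of application of discrete Hardy's inequalities. \emph{Markov Process. Related Fields} 5, 1999.

\bibitem{Quastel} J.~Quastel. Bulk diffusion in a system with site disorder. \emph{Ann. Probab.} 34, 2006.

\bibitem{Schmid} D.~Schmid. Mixing times for the simple exclusion process in ballistic random environment. \emph{Electron. J. Probab.} 24, 2019.

\bibitem{TY} P.~Tang and S.~Yang. Cutoff of the interchange process with inhomogeneous conductances. arXiv:2611.36779, 2026.

\bibitem{TB} G.~Tripathy and M.~Barma. Driven lattice gases with quenched disorder: exact results and different macroscopic regimes. \emph{Phys. Rev. E} 58, 1998.

\bibitem{Wilson} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

\end{thebibliography}

\end{document}
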